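\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bp}{\mathbf p}
\newcommand{\be}{\mathbf e}
\newcommand{\bh}{\mathbf h}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\spt}{spt}
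\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Boundary regularity at rough curves]{Boundary regularity of $2d$ minimizing currents at rough curves with arbitrary multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be a two-dimensional area-minimizing current with $\partial T=Q\cur\Gamma$, and let $q\in\Gamma$ be a point of lower density less than $\frac{Q+1}2$. For $\Gamma$ of class $C^{3,\alpha}$, De Lellis, Nardulli and Steinbr\"uchel proved that near $q$ the current is a finite sum of classical minimal surfaces which meet transversally along $\Gamma$. We show that this holds whenever $\Gamma$ is $C^{1,\mathrm{Dini}}$, and that the Dini condition is sharp. The decomposition into disjoint embedded minimal half-discs needs much less. We prove it for all $C^1$ arcs, and more generally for all arcs which are sufficiently flat at every scale, rectifiable or not. The ambient space can be any smooth Riemannian manifold. The proof uses no center manifold.
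\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a smooth Riemannian manifold of dimension $2+n$. Let $T$ be a two-dimensional area-minimizing integer rectifiable current in an open subset of $\Sigma$, with $\partial T=Q\cur\Gamma$ for an embedded arc $\Gamma$ and an integer $Q\ge1$. We study the points $q\in\Gamma$ at which
\begin{equation}\label{e:density}
\liminf_{r\downarrow0}\frac{\|T\|(\bB_r(q))}{\pi r^2}<\frac{Q+1}2 ,
\end{equation}
and we ask how smooth $\Gamma$ must be for $T$ to be a sum of classical surfaces near $q$.

For $Q=1$ regularity at such points is Allard's theorem \cite{All}, which is known to hold for $C^{1,\alpha}$ boundaries \cite{DuS,Bou}. In codimension one, higher multiplicities reduce to the theorem of Hardt and Simon \cite{HS,Wh}. For general $Q$ and $n$ the first result is due to De Lellis, Nardulli and Steinbr\"uchel \cite{DNS}, who treated $C^{3,\alpha}$ arcs in Euclidean space. Fleschler and Resende \cite{FR} extended the theory to Riemannian manifolds and to currents of dimension $m\ge3$. There the singular points of density $\frac Q2$ form an $(m-3)$-rectifiable set, which can be nonempty \cite{F2}. Both \cite{DNS} and \cite{FR} build a center manifold with boundary $\Gamma$, and both assume $\Gamma\in C^{3,\alpha}$. For less regular boundaries, uniqueness of the tangent cone is known: see \cite{DNS2} for $C^{1,\alpha}$ arcs and \cite{F1} for $C^2$ boundaries of any dimension. Uniqueness does not prevent branch points or handles from accumulating at $q$.

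We separate the conclusion of \cite{DNS} into a topological part and a differentiable part.

\begin{definition}\label{d:regular}
We say that $T$ is \emph{sheeted} at $q$ if there are a neighborhood $U$ of $q$, relatively closed sets $\Lambda_1,\dots,\Lambda_J\subset U$, and positive integers $k_1,\dots,k_J$ with sum $Q$, such that:
\begin{itemize}
\item[(a)] the pair $(\Lambda_i,\Gamma\cap U)$ is homeomorphic to a half-disc together with its diameter, and $\Lambda_i\setminus\Gamma$ is a smooth embedded minimal surface;
\item[(b)] $\Lambda_i\cap\Lambda_l=\Gamma\cap U$ for $i\ne l$;
\item[(c)] $T\res U=\sum_ik_i\cur{\Lambda_i}$.
\end{itemize}
Following \cite{DNS}, we call $q$ \emph{regular} if in addition the $\Lambda_i$ are $C^1$ surfaces with boundary, and their tangent half-planes are distinct at each point of $\Gamma\cap U$.
\end{definition}

An arc is $C^{1,\mathrm{Dini}}$ if its unit tangent has a modulus of continuity $\omega$ with $\int_0^1\omega(r)\frac{dr}r<\infty$. This includes every $C^{1,\alpha}$ arc. Our first two theorems identify the Dini condition as the exact threshold for regularity.

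\begin{theorem}\label{t:Dini}
If $\Gamma$ is $C^{1,\mathrm{Dini}}$ and \eqref{e:density} holds, then $q$ is regular.
\end{theorem}

\begin{theorem}\label{t:sharp}
Let $\omega$ be a concave modulus of continuity with $\int_0^1\omega(r)\frac{dr}r=\infty$. There are an arc $\Gamma\ni0$ in $\R^3$ whose unit tangent has modulus $\omega$, and an area-minimizing current $T$ with $\partial T=2\cur\Gamma$ near $0$, such that $T$ has density $1$ at $0$ but $0$ is not regular.
\end{theorem}

The topological part survives far below this threshold. We say that $\Gamma$ is \emph{$\eps$-flat} near $q$ if, in a chart which is orthonormal at $q$, it has near $q$ a continuous injective parametrization $\gamma$ such that
\begin{equation}\label{e:flat}
\big|\gamma((1-\lambda)a+\lambda b)-(1-\lambda)\gamma(a)-\lambda\gamma(b)\big|\le\eps\,|\gamma(b)-\gamma(a)|
\end{equation}
for all $a,b$ and all $\lambda\in[0,1]$. This is a parametrized form of Reifenberg's condition. A $C^1$ arc is locally $\eps$-flat for every $\eps>0$. Other examples are Lipschitz graphs with small constant and chord-arc curves with constant close to $1$. So are the images of a line under plane quasiconformal maps of small dilatation, which can have Hausdorff dimension larger than $1$. For such arcs $\cur\Gamma$ is defined as the limit of the mollified curves, see Section \ref{s:books}. Our main result is the following.

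\begin{theorem}\label{t:main}
There is $\eps=\eps(Q,n)>0$ such that, if $\Gamma$ is $\eps$-flat near $q$ and \eqref{e:density} holds, then $T$ is sheeted at $q$. In particular this holds for every $C^1$ arc.
\end{theorem}

\begin{remark}
The proof allows any threshold below $\frac Q2+1$ in \eqref{e:density}, with $\eps$ depending on it. As in \cite{DNS}, we obtain no lower bound on the size of $U$. We make no claim about points of higher density, or about arcs for which $\eps$ is not small.
\end{remark}

\section{Outline of the proof}

In Section \ref{s:books} we fill a neighborhood of $\Gamma$ with spheres which link $\Gamma$ and are indexed by the points $z$ of the upper half-plane. We measure how $\spt T$ is spread on the sphere with index $z$ by numbers $\sigma_1(z)\ge\sigma_2(z)\ge\dots$, the first of which is the diameter. Theorem \ref{t:main} then reduces to two statements.
\begin{itemize}
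\item[(1)] Unless $\sigma_1$ vanishes near $q$, at some scale it is almost proportional to $\im z$.
\item[(2)] At such a scale, $T$ splits into two currents which meet only along $\Gamma$.
\end{itemize}
In \cite{DNS} the splitting is deduced from the power rate of convergence to the tangent cone. No such rate is available here. We use instead an induction on the levels $\sigma_k$, carried out in Section \ref{s:blowup}.

Section \ref{s:linear} contains the linear theory. It starts from the observation of \cite{DNS} that a nonzero, average-free, homogeneous Dir-minimizer which vanishes on a line has degree $1$. We add a Liouville theorem for minimizers which grow exponentially along the boundary.

Section \ref{s:approx} replaces the center manifold. Away from $\Gamma$, if $\sigma_1\le s$, we find a classical minimal graph within distance $Cs$ of $T$. Over it we approximate $T$ with errors which are superlinear in $s$. The one deep input is Almgren's approximation theorem, in the form given in \cite{DS3}. Approximation over minimal surfaces, or over other curved graphs, appears in \cite{BD,BDF,KW}.

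The main difficulty in (1) is to exclude that $\sigma_1$ vanishes to very high order. In Section \ref{s:order} we multiply $\sigma_1$ by the exponential of a subharmonic weight and look at a point where the product is almost maximal. If this point is very close to $\Gamma$, we contradict the Liouville theorem. Otherwise we contradict a Carleman estimate, proved in Section \ref{s:Carleman}. The idea of deriving Carleman estimates for multi-valued maps from inner and outer variations is due to Halavati and Spolaor \cite{HaS}. We need the estimate only on one disc, which is so small that a single minimal graph is an accurate enough reference.

Theorems \ref{t:Dini} and \ref{t:sharp} are proved in Sections \ref{s:Dini} and \ref{s:sharp}.

We follow \cite{Sim} for currents and \cite{DS1,DS2} for multi-valued maps $f=\sum_i\cur{f_i}$, their distance $\mathcal G$ and their graphs $\bG_f$. We write $\bar f$ for the average of the values of $f$, and $\diam f(x)$ for the diameter of the set of values. We often use that if $T=T'+T''$ is area-minimizing and $\|T\|=\|T'\|+\|T''\|$, then $T'$ is area-minimizing. Points of the upper half-plane $\HH$ are written $z=t+\ii y$, and $B_r^+(t)=B_r(t)\cap\HH$.

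\section{Flat arcs and open books}\label{s:books}

We call a metric $g$ on an open subset of $\R^{2+n}$ \emph{$\eps$-Euclidean} if it is induced by an embedding $X\mapsto(X,\Psi(X))$ with $\|D\Psi\|_{C^{10}}\le\eps$. The dimension of the target is fixed and depends only on $n$. By Nash's theorem the metric of $\Sigma$ becomes $\eps$-Euclidean on $\bB_{1/\eps}$ after we project on $T_q\Sigma$ and dilate. Near $q$, this change of chart at most doubles the constant in \eqref{e:flat}.

\subsection{A fibration of the complement of the arc}
Let $\gamma$ satisfy \eqref{e:flat} with $\eps$ small. Let $\gamma_y$ be its convolution with an even mollifier supported in $[-y,y]$. We consider only those $z=t+\ii y$ for which $\gamma$ is defined on $[t-y/\eps,t+y/\eps]$. Set
\[
\rho(z)=y|\gamma_y'(t)|,\qquad
\mathbb S(z)=\big\{X:\ (X-\gamma_y(t))\cdot\gamma_y'(t)=0,\ |X-\gamma_y(t)|=\rho(z)\big\}.
\]
Comparing $\gamma$ with its affine interpolant on $[t-y,t+y]$ gives $|\gamma(t+y)-\gamma(t-y)|=(2+O(\eps))\rho$ and
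\begin{equation}\label{e:moll}
|\gamma_y-\gamma|+y|\partial_y\gamma_y|+y^2|\nabla_{t,y}\gamma_y'|\le C\eps\rho .
\end{equation}
We call $\gamma$ \emph{normalized} if $\gamma(0)=0$ and $\gamma_1'(0)=e_1$. To \emph{normalize at $z$} means to reparametrize by $s\mapsto t+ys$ and to apply a similarity of ratio $1/\rho(z)$ which makes the curve normalized. By \eqref{e:moll}, $\log|\gamma_y'(t)|$ is $C\eps$-Lipschitz for the hyperbolic metric. So for a normalized curve
\begin{equation}\label{e:rho}
C_R^{-1}y^{5/4}\le\rho(z)\le C_R\,y^{3/4}\qquad\text{for }|z|\le R .
\end{equation}
In particular $\gamma$ is locally $\frac34$-H\"older, so $\mathcal H^2(\Gamma)=0$. Moreover the surface $(t,y)\mapsto\gamma_y(t)$, $|t|<R$, $0<y<1$, has area at most $C_R\eps$. Hence the currents $\cur{\gamma_y}$ converge as $y\downarrow0$, and the limit defines $\cur\Gamma$. It is the usual current when $\Gamma$ is rectifiable.

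\begin{lemma}\label{l:fibration}
For small $\eps$ the spheres $\mathbb S(z)$ are pairwise disjoint, avoid $\Gamma$, and together with $\Gamma$ fill a neighborhood of $\Gamma$. The map $\Pi$ which equals $z$ on $\mathbb S(z)$ is smooth, and it extends continuously by $\Pi(\gamma(t))=t$. For normalized curves $\gamma^j$ with $\eps_j\to0$, the maps $\Pi_j$ converge smoothly to $\Pi_0(X)=X_1+\ii|X-X_1e_1|$ on compact sets disjoint from the axis $\R e_1$.
\end{lemma}

The map $\Pi_0$ is the circular projection used in \cite{F1}.

\begin{proof}
We have $\gamma^j(t)\to te_1$ locally uniformly. By \eqref{e:flat}, $|\gamma^j(t)|\ge\frac12|\gamma^j(\pm R)|$ for $\pm t\ge R$. So the arcs converge to the axis in the local Hausdorff sense. The equations of $\mathbb S(z)$ converge smoothly on compact sets to $X_1=t$, $|X-te_1|=y$. Normalizing at $z$, we see that for small $\eps$ the points of $\mathbb S(z)$ have distance from $\Gamma$ between $\rho(z)/2$ and $2\rho(z)$.

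Given $X\notin\Gamma$ close to $\Gamma$, let $\gamma(t)$ be a nearest point and choose $y$ with $\rho(t+\ii y)=\dist(X,\Gamma)$. After normalizing at $t+\ii y$, the implicit function theorem gives a sphere through $X$. If two spheres meet, normalize at the index with the larger imaginary part. The other index $z'$ has $\rho(z')\ge\frac14$ and $|\gamma(t')|\le C$. By \eqref{e:flat} and \eqref{e:rho} it lies in a fixed compact subset of $\HH$, where the equations have only one solution. The remaining claims follow from the implicit function theorem and \eqref{e:rho}.
\end{proof}

\subsection{Flattening sequences}
An \emph{open book of multiplicity $Q$} is a current $\sum k_i\cur{H_i}$, where the $H_i$ are distinct half-planes (the \emph{pages}) with $\partial\cur{H_i}=\cur{\R e_1}$, and the $k_i$ are positive integers with sum $Q$. We recall from \cite[Proposition 4.1]{DNS2} that a two-dimensional area-minimizing cone with boundary $Q\cur{\R e_1}$ has density in $\{\frac Q2,\frac Q2+1,\frac Q2+2,\dots\}$, and that it is an open book if the density is $\frac Q2$.

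\begin{definition}\label{d:flattening}
Consider a sequence $(T_j,\gamma^j,g_j)$ with the following properties. The curves $\gamma^j$ are normalized and $\eps_j$-flat, the metrics $g_j$ are $\eps_j$-Euclidean, and $\eps_j\to0$. The currents $T_j$ are area-minimizing and have no boundary off $\Gamma_j$. All objects, including $\Pi_j$, are defined on sets which exhaust the space.

A \emph{zoom} of the sequence is obtained by passing to a subsequence and normalizing at a bounded sequence $z_j\in\HH$. The sequence is \emph{$Q$-flattening} if every zoom has a subsequence which converges, off the axis, to an open book of multiplicity $Q$.
\end{definition}

A zoom of a flattening sequence is flattening. By minimality, masses and supports converge off the axis as well.

\begin{remark}\label{r:pieces}
Let $D\Subset\HH$ be open and connected, and let $Z_j$ be relatively open and closed in $\spt T_j\cap\Pi_j^{-1}(D)$. Then $T_j\res Z_j$ is area-minimizing and has no boundary over $D$. By the constancy theorem its image under $\Pi_j$ is $m_j\cur D$ for an integer $m_j$, its \emph{degree}.

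Suppose that $T_j\to\sum k_i\cur{H_i}$. Since masses add and converge, a subsequence of $T_j\res Z_j$ converges over $D$ to $\sum k_i'\cur{H_i}$, where $0\le k_i'\le k_i$ and $\sum k_i'=m_j$. If the degree is positive, then $Z_j$ meets $\Pi_j^{-1}(z)$ for every $z\in D$. Conversely, if $Z_j$ meets $\Pi_j^{-1}(z)$ for a fixed $z\in D$, then the degree is positive for large $j$, by the monotonicity formula.
\end{remark}

\begin{proposition}\label{p:flattening}
Let $T_j$ satisfy \eqref{e:density} at points $q_j$, and let $\Gamma_j$ be $\eps_j$-flat near $q_j$, with $\eps_j\to0$. Then a subsequence, suitably magnified about $q_j$, is $Q$-flattening.
\end{proposition}

\begin{proof}
We first note a compactness property. Suppose that the curves are normalized and that the masses of the $T_j$ are bounded in a ball. The surface $\gamma^j_y(t)$, $0<y<1$, and the affine homotopy from $\gamma^j_1$ to the axis have locally vanishing area. Adding $Q$ copies of them to $T_j$ gives integral currents with boundary $Q\cur{\R e_1}$, which minimize Euclidean mass up to errors $o(1)$. The proof of \cite[Theorem 34.5]{Sim} then shows that a subsequence of $T_j$ converges, with its mass measures, to a minimizer with boundary $Q\cur{\R e_1}$. For such a minimizer the mass ratios centered on the axis are nondecreasing.

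Write $\mu_j(p,r)=\|T_j\|(\overline\bB_r(p))/\pi r^2$. By \eqref{e:density} we can magnify so that $q_j=0$, the metrics tend to the Euclidean one, and $\mu_j(0,1)\le\frac{Q+1}2$. The limit in $\bB_1$ has density $\frac Q2$ at $0$, so its tangent cones are open books. By a diagonal argument we can magnify further so that $T_j$ converges to an open book in the whole space.

We claim that $\limsup_j\mu_j(p_j,r_j)\le\frac Q2$ for all bounded sequences $p_j\in\Gamma_j$ and $r_j>0$. Otherwise there is $\eta\in(0,1)$ with $\mu_j(p_j,r_j)\ge\frac Q2+\eta$ along a subsequence. Any such radii tend to $0$, and we take $r_j$ to be the largest one below $1$. Rescaling $\bB_{r_j}(p_j)$ to the unit ball, we obtain in the limit a minimizer whose mass ratio equals $\frac Q2+\eta$ at all radii larger than $1$. Its tangent cone at infinity has this density, which is impossible.

Thus each zoom subconverges to a minimizer whose mass ratios at $0$ are at most $\frac Q2$. Such a minimizer is a cone, and hence an open book.
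\end{proof}

\subsection{Separation numbers}
The \emph{fiber} over $z\in\HH$ is $F(z)=\spt T\cap\mathbb S(z)$. For $k\ge1$, let $\sigma_k(z)$ be the least $s$ such that $F(z)$ can be covered by $k$ sets of diameter at most $s$. We also set $\sigma_0=2\rho$. Then $\sigma_0\ge\sigma_1\ge\sigma_2\ge\dots$, and $\sigma_1=\diam F$. Normalizing at $z_0$ replaces $\sigma_k(z)$ by $\sigma_k(t_0+y_0z)/\rho(z_0)$.

\begin{definition}
A flattening sequence is \emph{$k$-linear} if, for every $l\le k$, we have $\sigma_l^j(\ii)>0$ for large $j$ and $\sigma_l^j/\sigma_l^j(\ii)\to y$ uniformly on bounded subsets of $\HH$.
\end{definition}

Every flattening sequence is $0$-linear. The two main steps of the proof are the following.

\begin{theorem}\label{t:order}
Let $T_j$ be a flattening sequence such that no $\sigma_1^j$ vanishes identically near $0$. Then there are $r_j\to0$ such that the zoom at $\ii r_j$ is $1$-linear.
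\end{theorem}

\begin{theorem}[Decomposition]\label{t:decomposition}
Let $T_j$ be a $1$-linear flattening sequence. For large $j$, the set $\spt T_j\cap\Pi_j^{-1}(B_1^+)$ is the union of two disjoint relatively closed sets, each of which meets every fiber.
\end{theorem}

\subsection{From Theorems \ref{t:order} and \ref{t:decomposition} to Theorem \ref{t:main}}\label{s:reduction}
By Proposition \ref{p:flattening} it suffices to show that all but finitely many members of a $Q$-flattening sequence are sheeted at $0$. We prove this by induction on $Q$, together with the fact that $\Pi_j$ maps each sheet homeomorphically onto a half-disc. We are free to pass to subsequences and to zoom at points $\ii r_j$ with $r_j\to0$.

Suppose first that each $\sigma_1^j$ vanishes near $0$. After zooming, we may assume that it vanishes on sets which exhaust $\HH$. Then $\Pi_j$ restricts to a proper continuous bijection, hence a homeomorphism, from a neighborhood of $0$ in $\spt T_j$ onto a half-disc with its diameter. For large $j$ the support is smooth over $B_1^+$. Otherwise we could zoom at singular points and contradict the case $s=0$ of Theorem \ref{t:approx} below. So $T_j$ is a single sheet with multiplicity $Q$.

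In the remaining case we apply Theorem \ref{t:order} and then Theorem \ref{t:decomposition}. By Remark \ref{r:pieces}, the two sets carry area-minimizing currents of positive degrees $Q'$ and $Q''$, with $Q'+Q''=Q$. In particular this case does not occur for $Q=1$. After one more zoom, the same remark shows that these currents form a $Q'$-flattening and a $Q''$-flattening sequence. The induction hypothesis applies to both. Since $\|T_j\|(\Gamma_j)=0$, the proof is complete.\qed

\section{Multi-valued functions}\label{s:linear}

We use the following facts from \cite{DS1} about a locally Dir-minimizing map $N$ on a planar domain.
\begin{itemize}
\item It satisfies interior H\"older estimates. Locally bounded sequences of such maps subconverge, locally uniformly and in energy, to such maps.
\item Outer variations give $\Delta|N|^2=2|DN|^2$. Inner variations show that the Hopf differential $\Phi=|N_t|^2-|N_y|^2-2\ii\,N_t\cdot N_y$ is holomorphic. Here and below products are summed over the values.
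\item Outside a discrete set, $N$ is locally a sum of harmonic functions, any two of which are identical or nowhere equal.
\end{itemize}
By the last fact, if the domain is connected, $\bar N=0$ and $|N|\not\equiv0$, then the zeros of $|N|$ are isolated.

\begin{theorem}\label{t:Liouville}
Let $N$ be locally Dir-minimizing in $\HH$, with $\bar N=0$. Assume that $|N|\to0$ as $y\downarrow0$, locally uniformly in $t$.
\begin{itemize}
\item[(a)] If $|N|$ grows at most polynomially, then $N=\sum_i\cur{a_iy}$ for some vectors $a_i$.
\item[(b)] If $|N|\le C\exp(\kappa t+C\sqrt y)$ for some real $\kappa\ne0$, then $|N|\equiv0$.
\end{itemize}
\end{theorem}

\begin{proof}
Assume that $|N|\not\equiv0$.

\step{Step 1. Boundary behavior.}
The function $|N|$ is subharmonic, so $|N(z)|\le Cy\sup_{B_2^+(t)}|N|$ for $y\le1$. By Caccioppoli's inequality, the mean of $|DN|^2$ on $B_{y/2}(z)$ is then at most $C\sup_{B_4^+(t)}|N|^2$. So the energy in a bounded part of the strip $\{y<\delta\}$ is $O(\delta)$.

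Let $\Xi$ be a compactly supported diffeomorphism of $\overline\HH$. The map $N\circ\Xi$ obeys the same bounds. We can therefore interpolate between $N$ in $\{y<\delta\}$ and $N\circ\Xi$ in $\{y>2\delta\}$ at a cost $O(\delta)$; see \eqref{e:interpolation} below. Hence inner variations tangent to the real axis are admissible. This has two standard consequences. First, $\Phi$ extends by reflection to an entire function. Second, the frequency $r\int_{B_r^+}|DN|^2/\int_{\partial B_r\cap\HH}|N|^2$ is nondecreasing, and it is constant only if $N$ is homogeneous.

\step{Step 2. Proof of (a).}
We recall the argument of \cite{DNS} for a map $N$ which is homogeneous of degree $I$. Its singular set is discrete and invariant under dilations, hence empty. So $N=\sum_i\cur{a_i\im z^I}$, and $I$ is a positive integer. If $I\ge2$, then $|N|$ vanishes on a ray. Thus $I=1$.

In general, the normalized blow-ups of $N$ at $0$ subconverge to a nonzero homogeneous minimizer; the bounds of Step 1 prevent any loss of energy at the real axis. If the growth is polynomial, the frequency is bounded, and the same holds for the blow-downs. The frequency therefore tends to $1$ both at $0$ and at $\infty$. So $N$ is homogeneous of degree $1$.

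\step{Step 3. Proof of (b).}
By dilation and reflection we may take $\kappa=1$. Step 1 and the mean value property give $|e^{-2z}\Phi|\le Ce^{C\sqrt{|y|}}$ in the whole plane. By the Phragm\'en--Lindel\"of principle, $e^{-2z}\Phi$ is constant. The constant is negative, because a blow-up at $0$ has Hopf differential $-\sum|a_i|^2<0$. We normalize $N$ so that $\Phi=-e^{2z}$.

Let $v=e^{-t}N$. Denote by $\langle\cdot\rangle$ the limit of $\frac1{2L}\int_{-L}^L\cdot\;dt$ along a suitable sequence $L\to\infty$, taken in the sense of measures on $\{y>0\}$. Set
\[
m=\langle|v|^2\rangle,\qquad \mathsf A=\langle|v_t|^2\rangle,\qquad \mathsf B=\langle|v_y|^2\rangle,\qquad \mathsf E=\langle v_t\cdot v_y\rangle .
\]
For $m$ the convergence is locally uniform, by the H\"older estimates. We have $\langle v\cdot v_t\rangle=0$ and $2\langle v\cdot v_y\rangle=m'$. Averaging the equations $\Phi=-e^{2z}$ and $\Delta|N|^2=2|DN|^2$ gives
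\[
m+\mathsf A-\mathsf B=-\cos2y,\qquad m'+2\mathsf E=\sin2y,\qquad 4m+m''=2(m+\mathsf A+\mathsf B).
\]
In terms of $p=m-\sin^2y$ these identities read
\[
p''=4\mathsf A,\qquad p'=-2\mathsf E,\qquad \mathsf B=\mathsf A+p+\cos^2y .
\]
So $p$ is convex. Since $p=O(y^2)$ near $0$, both $p$ and $p'$ are nonnegative. The densities of the absolutely continuous parts satisfy $\mathsf E^2\le\mathsf A\mathsf B$. Hence, almost everywhere,
\[
p'^2\le p''\big(\tfrac14p''+p+1\big).
\]
Put $\mathsf g=p'/(1+p)$ and $\mathsf k=p''/(1+p)$. Then $\mathsf g^2\le\mathsf k+\mathsf k^2/4$, which implies $\mathsf k\ge\mathsf g^2-\mathsf g^4/4$. The singular part of $p''$ is nonnegative, so $\mathsf g'\ge-\mathsf g^4/4$ in the sense of distributions. If $\mathsf g$ were positive somewhere, we would get $\mathsf g\ge cy^{-1/3}$ and $\log(1+p)\ge cy^{2/3}$ for large $y$. This contradicts $m\le Ce^{C\sqrt y}$. Therefore $m=\sin^2y$.

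In particular $m(\pi)=0$, so there are $t_l$ with $\int_{t_l}^{t_l+1}|v(t+\ii\pi)|^2\,dt\to0$. The maps $e^{-t_l}N(\cdot+t_l)$ subconverge to an average-free minimizer which vanishes on a segment. Its Hopf differential is $-e^{2z}$, so it is not identically zero. This is a contradiction.
\end{proof}

\section{Approximation over minimal graphs}\label{s:approx}

In this section and the next we write $X=(x,w)\in\R^2\times\R^n$, $\bp(X)=x$, $\bC_r=B_r\times\R^n$ and $e_{12}=e_1\wedge e_2$. We fix $R>1$ and $\Theta_0>0$. Constants may depend on $Q,n,R,\Theta_0$, and $\eps$ is small in terms of these.

\begin{assumption}\label{a:cylinder}
$S$ is an integral current in $\bC_R$ with no boundary there. It is area-minimizing for an $\eps$-Euclidean metric $g$ on $\bC_R\cap\{|w|<1\}$, and
\[
\bp_\sharp S=Q\cur{B_R},\qquad\spt S\subset\{|w|\le\eps\},\qquad\|S\|(\bB_r(X))\le\Theta_0r^2\quad\text{for all }X,r .
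\]
A map $\Pi:\spt S\to\R^2$ with $\Lip(\Pi-\bp)\le\eps$ is given. We write $F(X)=\Pi^{-1}(\Pi(X))$.
\end{assumption}

Let $\mathcal A(x,w,p)$ be the area integrand of $g$ for graphs. We call $u$ a \emph{minimal graph} if it is a smooth single-valued critical point of $\int\mathcal A(x,u,Du)$. The second variation at $u$ is
\[
\cJ(f)=\sum_i\int_{B_1}\frac{d^2}{dt^2}\Big|_{t=0}\mathcal A(x,u+tf_i,Du+tDf_i)\,dx ,
\]
and its single-valued critical points are the \emph{Jacobi fields}. For the graphs used below, the integrand of $\cJ$ is $|Df|^2+O(\eps)(|f|^2+|Df|^2)$. In particular $\cJ$ is coercive on $W^{1,2}_0$. Since $\cJ$ is quadratic,
\begin{equation}\label{e:split}
\cJ(f)=\cJ(f-\bar f)+Q\cJ(\bar f).
\end{equation}

\begin{theorem}\label{t:approx}
There is $\beta\in(0,\frac16)$ with the following property. Let Assumption \ref{a:cylinder} hold, and suppose that $\diam F(X)\le s$ for all $X$, where $0\le s\le3\eps$. Then there is a minimal graph $u$ on a neighborhood of $\overline B_1$ with $\|u\|_{C^5}\le C\eps$ and $|w-u(x)|\le Cs$ on $\spt S\cap\bC_1$. There is also a Lipschitz $Q$-valued map $f$ on $B_1$ for which the following hold.
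\begin{itemize}
\item[(a)] $|f|\le Cs$, $\Lip f\le Cs^\beta$, $\int|Df|^2\le Cs^2$ and $\|S-\bG_{u+f}\|(\bC_1)\le Cs^{2+\beta}$.
\item[(b)] For $X=(x,w)\in\spt S\cap\bC_1$, the map $(x',w')\mapsto w'-u(x')$ is $(1+C\eps)$-bi-Lipschitz on $F(X)$. Its image is within Hausdorff distance $Cs^{1+\beta}$ of the set of values of $f(x)$.
\item[(c)] Let $N=f-\bar f$. If $N'$ is Lipschitz, $|N'|\le\frac18$, and $N'=N$ near $\partial B_1$, then
\begin{equation}\label{e:almostmin}
\cJ(N)\le\cJ(N')+Cs^{2+\beta}+C\int(|N'|+|DN'|)^3 .
\end{equation}
\end{itemize}
\end{theorem}

\subsection{Approximation over a given graph}
We use two results of \cite{DS3}. Let $S$ be an integral current with no boundary in $\bC_{4r}$ and with $\bp_\sharp S=Q\cur{B_{4r}}$. Define the excess measure and the excess by
\[
\be(A)=\|S\|(A\times\R^n)-Q|A|=\frac12\int_{A\times\R^n}|\vec S-e_{12}|^2\,d\|S\|,\qquad E=r^{-2}\be(B_{4r}).
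\]
\begin{itemize}
\item[(A1)] If $CE<\delta<1$, then over the subset of $B_{3r}$ where the maximal function of $\be$ is less than $\delta$, the current $S$ is the graph of a $Q$-valued map with Lipschitz constant $C\sqrt\delta$. Minimality is not needed here \cite[Proposition 3.2]{DS3}.
\item[(A2)] Suppose that $S$ is area-minimizing in a submanifold with second fundamental form bounded by $\mathbf A$, which is a graph with small gradient over a subspace containing $\R^2\times\{0\}$. Suppose that $E'=E+r^2\mathbf A^2$ is small. Then $|\vec S-e_{12}|\le CE'^{\beta_0}$ in $\bC_r$ outside a set of mass at most $CE'^{1+\beta_0}r^2$. The exponent $\beta_0\in(0,\frac12]$ depends only on $Q$ and the dimensions. This follows from Almgren's approximation \cite[Theorem 2.4]{DS3} and the Taylor expansion of the area.
\end{itemize}

\begin{lemma}\label{l:approx}
Let Assumption \ref{a:cylinder} hold. Let $u$ be a minimal graph on $B_R$ with $\|u\|_{C^1}\le\eps$, and suppose that $|w-u(x)|\le s$ on $\spt S$, where $0<s\le\eps$. Then there is a map $f$ which satisfies (a), (b) and (c). Moreover there is a Jacobi field $v$ with $|v-\bar f|\le Cs^{1+\beta}$ on $B_1$.
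\end{lemma}

\begin{proof}
Fix radii $R>R_1>\dots>R_4>1$. Interior estimates give $\|u\|_{C^5(B_{R_1})}\le C\eps$. In Steps 1--3 we use the coordinates $(x,w-u(x))$, in which $u=0$ and $g$ is $C\eps$-close to the Euclidean metric in $C^4$. The symbols $\vec S$, $\|S\|$ and $\be$ refer to the Euclidean structure of these coordinates. The exponent $\beta$ will be decreased finitely many times.

\step{Step 1. The excess is $O(s^2)$.}
At the point $(x,0)$ consider the differential of $\xi\mapsto|\xi|_g$ at $e_{12}$. On $e_{12}$ and on the tangent space to the Grassmannian it agrees with a form $a\,dx^1\wedge dx^2+\sum_kdw^k\wedge\alpha_k$, where $a$ and the $1$-forms $\alpha_k$ involve only $x$. Let
\[
\omega=a\,dx^1\wedge dx^2+d\Big(\sum_kw^k\alpha_k\Big).
\]
This form is closed. For fixed $x$, regard $|\xi|_g-\omega(\xi)$ as a function of $w$ and of a unit simple $2$-vector $\xi$. It vanishes at $(0,e_{12})$ together with its first derivatives; for the derivatives in $w$ this is the minimal surface system. It differs from $\frac12|\xi-e_{12}|^2$ by a function of $C^2$ norm at most $C\eps$. Hence
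\begin{equation}\label{e:calib}
|\xi|_g-\omega(\xi)=\big(\tfrac12+O(\eps)\big)|\xi-e_{12}|^2+O(|w|^2).
\end{equation}

Let $R_2\le r<r'\le R_1$. Choose a cutoff $\chi$ which equals $0$ on $B_r$ and $1$ near and outside $\partial B_{r'}$. Let $S'$ be the image of $S$ under $(x,w)\mapsto(x,\chi w)$. Then $S'=Q\cur{B_r}$ in $\bC_r$. The differential of this map preserves the $e_{12}$ component of $\xi$, and the other components of the image are at most $C|\xi-e_{12}|+Cs|D\chi|$. So the excess measure of $S'$ on $B_{r'}$ is at most $C\be(B_{r'}\setminus B_r)+Cs^2(r'-r)^{-2}$. Since $(S-S')(\omega)=0$, minimality and \eqref{e:calib} give
\[
\be(B_r)\le C\be(B_{r'}\setminus B_r)+Cs^2(r'-r)^{-2}.
\]
Hole filling and the usual iteration lemma yield $\be(B_{R_2})\le Cs^2$.

\step{Step 2. Proof of (a).}
Let $\ell=s^{1-\beta_0/4}$ and $\kappa=\beta_0^2/4$. Cover $B_{R_3}$ with discs $B_{\ell/2}(x_l)$ such that the discs $B_{5\ell}(x_l)$ have bounded overlap. By Step 1,
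\[
E_l:=\ell^{-2}\be(B_{5\ell}(x_l))+\ell^2\le Cs^{\beta_0/2}.
\]
We pass to the isometric embedding, and we apply (A2) with $r=\ell$ over the tangent plane to the minimal graph at $x_l$. This is legitimate, because $s\ll\ell$ and that tangent plane turns by at most $C\ell$ on $B_{5\ell}(x_l)$. For the same reason $E'\le CE_l$. Summing over $l$, we find that $|\vec S-e_{12}|\le Cs^{2\kappa}$ in $\bC_{R_3}$ outside a set of mass at most
\[
C\sum_lE_l^{1+\beta_0}\ell^2\le Cs^{2+2\kappa}+C\ell^{2+2\beta_0}\le Cs^{2+2\kappa}.
\]
Therefore, on $B_{R_3}$, we have $\be\le Cs^{4\kappa}\mathcal L^2+\be'$, where $\be'$ has mass at most $Cs^{2+2\kappa}$.

Let $\mathcal K\subset B_{R_4}$ be the set where the maximal function of $\be\res B_{R_3}$ is less than $s^\kappa$. The weak $L^1$ estimate gives $|B_{R_4}\setminus\mathcal K|\le Cs^{2+\kappa}$. The mass of $S$ over $B_{R_4}\setminus\mathcal K$ obeys the same bound. Apply (A1) on discs of a small fixed radius, and use $|w|\le s$ to compare distant points. This shows that over $\mathcal K$ the current is the graph of a map with Lipschitz constant $Cs^{\kappa/2}$. Extend this map to $B_{R_4}$ by \cite[Theorem 1.7]{DS1}, and project its values onto $\{|w|\le s\}$. The resulting map $f$ satisfies (a) on $B_{R_4}$.

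\step{Step 3. Proof of (b).}
By (a) and the monotonicity formula, every point of $\spt S$ near $\bC_1$ is within $Cs^{1+\beta/2}$ of the graph of $f$. After halving $\beta$, the vertical coordinate of $\spt S$ over $B_{2s}(x)$ therefore lies in the open $Cs^{1+\beta}$-neighborhood $\mathcal N$ of the values of $f(x)$. Two points of $F(X)$ satisfy $|x'-x''|\le C\eps|w'-w''|$. This gives the bi-Lipschitz bound, and it shows that the image of $F(X)$ lies in $\mathcal N$.

It remains to see that the image meets every component $\mathcal N'$ of $\mathcal N$. The current $S\res(B_{2s}(x)\times\mathcal N')$ has no boundary over $B_{2s}(x)$. Its projection has positive multiplicity, because $|\mathcal K\cap B_s(x)|>0$. On its support, $\Pi-\Pi(X)$ differs from $\bp-x$ by at most $C\eps s<s$. By homotopy invariance of the degree, $\Pi$ takes the value $\Pi(X)$ on that support.

\step{Step 4. Proof of (c), and the Jacobi field.}
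Let $f'$ be Lipschitz, with $|f'|\le\frac12$ and $f'=f$ near $\partial B_1$. Compare $S$ with $S+\bG_{u+f'}-\bG_{u+f}$, and expand the areas of the two graphs. The first order terms agree because $u$ is minimal, and the remainders are cubic. By (a) we obtain
\begin{equation}\label{e:fmin}
\cJ(f)\le\cJ(f')+Cs^{2+\beta}+C\int(|f'|+|Df'|)^3 .
\end{equation}
Taking $f'=N'-\bar N'+\bar f$, and using \eqref{e:split} and $\cJ(\bar N')\ge0$, we get (c).

Let $v$ be the Jacobi field with $v=\bar f$ on $\partial B_1$. The $L^p$ theory gives $\|v\|_{W^{1,3}}^3\le C\|\bar f\|_{W^{1,3}}^3\le Cs^{2+\beta}$. Approximating $v-\bar f$ in $W_0^{1,3}$ by test functions, we may use $f'=N+v$ in \eqref{e:fmin}. This gives $\cJ(\bar f-v)=\cJ(\bar f)-\cJ(v)\le Cs^{2+\beta}$. So $\int|D(\bar f-v)|^p\le Cs^{2+\beta}$ for $p=2$ and for $p=3$, and hence for $p=2+\beta/2$. Morrey's inequality gives $|\bar f-v|\le Cs^{(2+\beta)/p}$, and this exponent is larger than $1$.
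\end{proof}

\subsection{Proof of Theorem \ref{t:approx}}
We improve the minimal graph by iteration. Suppose that $u$ is a minimal graph on $B_r$, where $1\le r\le R$ and $\|u\|_{C^{2,1/2}}\le\sqrt\eps$. Suppose that $|w-u(x)|\le h$ on $\spt S\cap\bC_r$, where $h\ge s$. Let $\delta\in(0,\frac16)$ be such that $\delta^{-6}h$ is small. We claim that there is a minimal graph $u'$ on $B_{r-3\delta}$ with
\begin{equation}\label{e:improve}
\|u'-u\|_{C^{2,1/2}}\le C\delta^{-6}h,\qquad|w-u'(x)|\le C\delta^{-6}(s+h^{1+\beta})\quad\text{on }\spt S\cap\bC_{r-3\delta}.
\end{equation}

Apply Lemma \ref{l:approx} on discs $B_{2\delta}(x_l)\subset B_r$, rescaled to radius $2$. By (b), we obtain Jacobi fields $v_l$ on $B_\delta(x_l)$ such that, on $\spt S$ over these discs,
\[
|w-u-v_l|\le e:=C(s+\delta^{-\beta}h^{1+\beta})\le Ch .
\]
Hence $|v_l|\le Ch$, and $|v_l-v_{l'}|\le2e$ on overlaps. Glue the $v_l$ with a partition of unity on $B_{r-3\delta}$ subordinate to the discs $B_{\delta/2}(x_l)$. By interior estimates, the result $v$ has $C^{2,1/2}$ norm at most $C\delta^{-3}h$, and it solves the Jacobi equation up to an error $C\delta^{-3}e$ in $C^{0,1/2}$. So $u+v$ solves the minimal surface system up to an error $C\delta^{-3}e+C\delta^{-6}h^2$. The linearized operator is a small perturbation of the Laplacian. The contraction principle therefore gives a correction of this size in $C^{2,1/2}$, with zero boundary values. This proves \eqref{e:improve}.

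Start from the small minimal graph with zero boundary values on $B_R$, and from $h_0=C\eps$. As long as $h_i^{1+\beta}>s$, use \eqref{e:improve} with $\delta=h_i^{\beta/24}$. It replaces $h_i$ by $h_{i+1}=h_i^{1+\beta/2}$. For small $\eps$, the total loss of radius is less than $(R-1)/4$, and the $C^{2,1/2}$ norms stay below $\sqrt\eps$.

If $s=0$, the graphs converge to a minimal graph which contains the support of $S$, and we take $f=Q\cur0$. If $s>0$, we stop when $h_i^{1+\beta}\le s$ and use \eqref{e:improve} once more, with a small fixed $\delta$. This gives $|w-u(x)|\le Cs$ over $B_{(1+R)/2}$. In both cases $|u|\le C\eps$, and interior estimates bound the derivatives of $u$ by $C\eps$ on a smaller disc. Lemma \ref{l:approx} now provides $f$.\qed

\subsection{Two consequences}
Let $\boldsymbol\xi$ be Almgren's bi-Lipschitz embedding of the space of $Q$-points into a Euclidean space, and let $\boldsymbol\rho$ be the Lipschitz retraction onto its image \cite[Theorem 2.1]{DS1}. To interpolate between two maps $N'$ and $N''$ with a cutoff $\chi$ means to take
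\begin{equation}\label{e:interpolation}
\boldsymbol\xi^{-1}\circ\boldsymbol\rho\big(\chi\,\boldsymbol\xi(N')+(1-\chi)\,\boldsymbol\xi(N'')\big).
\end{equation}

\begin{corollary}\label{c:compact}
Let $N$ be as in Theorem \ref{t:approx}, with $s>0$.
\begin{itemize}
\item[(i)] There is $\alpha>0$ such that, if $B_{2r}(x_0)\subset B_1$, $r\ge\sqrt s$ and $x\in B_r(x_0)$, then
\[
\mathcal G(N(x),N(x_0))\le C\Big(\frac{|x-x_0|}r\Big)^\alpha\sup_{B_{2r}(x_0)}|N|+Cs^{1+\beta/4}.
\]
\item[(ii)] For a sequence with $\eps_j\to0$, the maps $N_j/s_j$ subconverge locally uniformly in $B_1$ to an average-free locally Dir-minimizing map.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Let $H$ denote the supremum. For all the competitors used here, the cubic term in \eqref{e:almostmin} is $O(s^{2+\beta})$. The competitor $(1-\chi^2)N$, with $\chi$ a cutoff in $B_{2r}(x_0)$, bounds the energy on $B_{3r/2}(x_0)$ by $CH^2+Cs^{2+\beta}$.

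Next let $B_{2\varrho}(x)\subset B_{3r/2}(x_0)$. Use \eqref{e:interpolation} with $N''=N$, and with the mean of $\boldsymbol\xi(N)$ on $B_{2\varrho}(x)\setminus B_\varrho(x)$ in place of $\boldsymbol\xi(N')$. The Poincar\'e inequality gives
\[
\int_{B_\varrho(x)}|DN|^2\le C\int_{B_{2\varrho}(x)\setminus B_\varrho(x)}|DN|^2+CH^2\varrho^2+Cs^{2+\beta}.
\]
By hole filling, the left side is at most $C(\varrho/r)^{2\alpha}H^2+Cs^{2+\beta}$. Its square root controls the difference between the means of $\boldsymbol\xi(N)$ on $B_\varrho(x)$ and on $B_{\varrho/2}(x)$. Sum over dyadic radii down to $\varrho=s$, and use $\Lip N\le Cs^\beta$ below that radius. This proves (i).

(ii) By (i), a subsequence converges locally uniformly, and weakly in $W^{1,2}$, to a map $N_\infty$. Let $N'$ agree with $N_\infty$ outside $B_r$, where $r<1$. Given $\delta>0$, choose an annulus in $B_1\setminus B_r$ on which $N_\infty$ and a subsequence of $N_j/s_j$ have energy less than $\delta$. Across it, interpolate between a Lipschitz approximation of $N'$ and $N_j/s_j$. If the approximation is good enough and $j$ is large, the energy in the annulus is at most $C\delta$. Insert $s_j$ times this map in \eqref{e:almostmin}. The cubic term is $o(s_j^2)$. Letting $j\to\infty$ and then $\delta\to0$, we see that $N_\infty$ has no more energy than $N'$.
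\end{proof}

\begin{corollary}\label{c:smallscale}
Let Assumption \ref{a:cylinder} hold with $R=4$ and $0\in\spt S$. Suppose that $\diam F(X)\le\eps\max\{|X|,r\}^2$ for some $r\in(0,1)$. Then the dilation of $S$ by $1/r$ satisfies Assumption \ref{a:cylinder} with $\sqrt\eps$ in place of $\eps$.
\end{corollary}

\begin{proof}
Only the height needs to be checked. Let $r_i=8^{-i}$. Suppose that the conclusion holds for the dilations by $1/r_0,\dots,1/r_m$, and that $r_m\ge r$. Theorem \ref{t:approx} gives minimal graphs $u_i$ on $B_{r_i}$ within distance $C\eps r_i^2$ of $\spt S$. The difference $u_i-u_{i-1}$ solves a linear elliptic system, so its gradient is at most $C\eps r_i$ on $B_{r_i/2}$. Hence $|Du_m|\le C\eps$ on $B_{4r_{m+1}}$, and the height of $S$ over this disc is at most $C\eps r_{m+1}$. The constant does not depend on $m$, so the induction continues down to the scale $r$.
\end{proof}

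\section{A Carleman estimate}\label{s:Carleman}

If $N$ is holomorphic and $\Delta\varphi>0$, then $e^\varphi|N|$ has no positive interior maximum. We prove a coarse version of this fact for the maps of Theorem \ref{t:approx}. Let $M$ be the disc $B_1$ with the metric induced by the graph of $u$. In this section derivatives and integrals refer to $M$.

\begin{proposition}\label{p:Carleman}
There is no sequence of currents as in Theorem \ref{t:approx}, with $\eps\to0$ and $s>0$, for which one can find numbers $\lambda\to\infty$ with $\lambda=o(|\log s|)$ and functions $\varphi\in C^2(B_1)$ with $\varphi(0)=0$ such that
\begin{gather}
C^{-1}\lambda\le|\nabla\varphi|\le C\lambda,\qquad|\nabla^2\varphi|\le C\lambda,\qquad\Delta\varphi\ge\lambda^{1/4},\label{e:weight}\\
|N(0)|\ge e^{-C\lambda}s,\qquad e^\varphi|N|\le C|N(0)|\quad\text{in }B_1,\label{e:max}
\end{gather}
with $C$ independent of the index.
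\end{proposition}

\begin{proof}
Suppose that there is such a sequence, and let $m=|N(0)|$.

\step{Step 1. First variations.}
Let $W=(0,N_i)$. The part of the integrand of $\cJ$ which is quadratic in the derivatives is $|(\nabla W)^\perp|^2+2\det(\nabla W)^\top$. The first term equals $|G\nabla N_i|^2$ for a smooth matrix field $G$ close to the identity. The second is a combination of $2\times2$ minors of $DN_i$. So, in terms of $V=GN$,
\[
\cJ(N)=\int|\nabla V|^2+\bG_V(\Omega).
\]
Here $\Omega$ is a combination of the forms $dw^k\wedge dw^l$, $w^k\,dw^l\wedge dx^i$ and $w^kw^l\,dx^1\wedge dx^2$. Its coefficients depend only on $x$ and are bounded in $C^2$.

Take a compactly supported vector field $Z$ and a compactly supported function $\theta$. They generate an inner and an outer variation of $V$, with total velocity $\dot V_i=\nabla_ZV_i+\theta V_i$. If $\|Z\|_{C^1}+\|\theta\|_{C^1}\le1$, the second derivative of $\cJ$ along either variation is $O(s^2)$. Using \eqref{e:almostmin} at the times $\pm s^{\beta/2}$, we see that the first derivative is $O(s^{2+\beta/2})$.

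The variation of the graph is generated by the vector field $(-Z,\theta w)$. On the $i$-th sheet this field differs from $(0,\dot V_i)$ by a tangent vector. By Cartan's formula, the first variation of $\bG_V(\Omega)$ is therefore the integral over the graph of $d\Omega$ contracted with $(0,\dot V_i)$.

Let $\mathsf S$ be the trace-free part of $\sum_i\nabla V_i\otimes\nabla V_i$. Whenever $\|Z\|_{C^1}+\|\theta\|_{C^1}\le e^{C\lambda}$, we conclude that
\begin{equation}\label{e:variation}
\Big|\int\mathsf S:\nabla Z+\theta|\nabla V|^2+V\cdot\nabla_{\nabla\theta}V\Big|\le C\int(|V|+|\nabla V|)|\dot V|+e^{-\lambda}m^2 .
\end{equation}
For the last term we used $s\le e^{C\lambda}m$ and $\lambda=o(|\log s|)$.

Take $Z=0$ and $\theta=\chi^2e^{2\varphi}$, with $\chi$ a cutoff. By \eqref{e:max} we get
\begin{equation}\label{e:Cacc}
\int_{B_{3/4}}e^{2\varphi}\big(|\nabla V|^2+\lambda^2|V|^2\big)\le C\lambda^2m^2 .
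\end{equation}

\step{Step 2. The weighted identity.}
Let $\psi=\varphi-\frac18\lambda^{1/4}|x|^2$, so that $\Delta\psi\ge\frac14\lambda^{1/4}$. Set
\[
\nu=\frac{\nabla\psi}{|\nabla\psi|},\qquad\mu=\frac{\Delta\psi}{2|\nabla\psi|^2},\qquad\mathsf a=\nabla_\nu V,\qquad\mathsf b=|\nabla\psi|V,\qquad\mathsf c=\nabla_{\nu^\perp}V .
\]
Then $0<\mu\le C/\lambda$. Let $Y=\nabla\psi/|\nabla\psi|^2$. Since $\mathsf S$ is trace-free and the dimension is two, $\mathsf S:\nabla Y=-2\mu\,\mathsf S(\nu,\nu)$. Therefore
\begin{align*}
e^{-2\psi}\,\mathsf S:\nabla(e^{2\psi}Y)&=(1-\mu)(|\mathsf a|^2-|\mathsf c|^2),\\
|\nabla V|^2+2V\cdot\nabla_{\nabla\psi}V&=|\mathsf a|^2+|\mathsf c|^2+2\,\mathsf a\cdot\mathsf b,\\
e^{-2\psi}\operatorname{div}(e^{2\psi}|V|^2\nabla\psi)&=2\,\mathsf a\cdot\mathsf b+2(1+\mu)|\mathsf b|^2 .
\end{align*}
Since $|\mathsf a|^2\le\frac32|\mathsf b|^2+3|\mathsf a+\mathsf b|^2$, the sum of the right sides satisfies
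\[
2|\mathsf a+\mathsf b|^2+\mu\big(2|\mathsf b|^2-|\mathsf a|^2+|\mathsf c|^2\big)\ge|\mathsf a+\mathsf b|^2+\frac\mu6\big(|\mathsf a|^2+|\mathsf b|^2+|\mathsf c|^2\big).
\]

Let $\chi$ be a cutoff which is supported in $B_{3/4}$ and equals $1$ on $B_{1/2}$. Use \eqref{e:variation} with $\theta=\chi e^{2\psi}$ and $Z=\theta Y$, and add the identity $\int\operatorname{div}(\theta|V|^2\nabla\psi)=0$. Here $\dot V=\theta(\mathsf a+\mathsf b)/|\nabla\psi|$. So the integral term on the right of \eqref{e:variation} is at most
\[
\int\theta\Big(|\mathsf a+\mathsf b|^2+\frac C{|\nabla\psi|^2}\big(|\mathsf a|^2+|\mathsf b|^2+|\mathsf c|^2\big)\Big),
\]
and it is absorbed because $\Delta\psi\to\infty$. The terms containing $\nabla\chi$ are supported in $B_{3/4}\setminus B_{1/2}$, where $e^{2\psi}\le e^{-\lambda^{1/4}/16}e^{2\varphi}$. We bound them by \eqref{e:Cacc}. Since $\mu|\mathsf b|^2=\frac12\Delta\psi\,|V|^2$, we obtain
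\[
\int_{B_{1/2}}e^{2\psi}|V|^2\le C\lambda^2e^{-\lambda^{1/4}/16}m^2 .
\]

On the other hand, \eqref{e:max} and Corollary \ref{c:compact}(i) with $r=1/\lambda$ give $|N|\ge m/2$ on a disc $B_{c/\lambda}$. So the left side is at least $c\lambda^{-2}m^2$. This is impossible for large $\lambda$.
\end{proof}

\section{Blow-up analysis and decomposition}\label{s:blowup}

\subsection{Clusters}
\begin{lemma}\label{l:clusters}
Let $k\ge2$ and let $D\subset\HH$ be compact and convex. Suppose that $m=\inf_D\sigma_{k-1}$ is positive and that $\sup_D\sigma_k\le m/10$. Then each fiber over $D$ is, in a unique way, the union of $k$ nonempty \emph{clusters} of diameter at most $\sigma_k(z)$ and at mutual distance at least $\frac45m$. Moreover $\spt T\cap\Pi^{-1}(D)$ is the union of $k$ disjoint compact \emph{pieces}, each of which meets every fiber in exactly one cluster.
\end{lemma}

\begin{proof}
Take an optimal covering of $F(z)$ by $k$ subsets. If one of them were empty, or if two were at distance less than $\frac45m$, we would have $\sigma_{k-1}(z)<m$. This proves the first claim.

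Since $\spt T$ is closed, for $z'$ close to $z$ the fiber $F(z')$ lies in the $\frac m{10}$-neighborhoods of the clusters of $F(z)$. It meets each of these neighborhoods, because $\sigma_{k-1}(z')\ge m$, and it meets each in exactly one cluster. So the clusters form a covering space of $D$. This covering is trivial because $D$ is convex.
\end{proof}

If the lemma applies at a point with two values $k\le k'$, then the clusters for $k'$ refine those for $k$.

\subsection{Limits of the separation numbers}
Let $\mathscr L$ be the class of functions on $\HH$ which have one of two forms: $cy$ with $c\ge0$, or $\max_a\diam N^a$ for finitely many average-free locally Dir-minimizing maps $N^a$.

\begin{lemma}\label{l:limits}
Let a $Q$-flattening sequence be $(k-1)$-linear, where $1\le k\le Q$. The following hold along a subsequence, with locally uniform convergence in $\HH$.
\begin{itemize}
\item[(a)] For $k\le l\le Q$ we have $\sigma_l^j/\sigma_{k-1}^j(\ii)\to c_ly$, and $c_Q=0$.
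\item[(b)] If $s_j>0$ and $\sigma_k^j/s_j$ is locally bounded, then it converges to an element of $\mathscr L$.
\end{itemize}
\end{lemma}

\begin{proof}
By Remark \ref{r:pieces}, the fibers converge in the Hausdorff distance to those of an open book. This gives (a) for $k=1$. We assume (a) for $k$, and we prove (b) for $k$ and (a) for $k+1$. Both are immediate if $c_k>0$. So let $c_k=0$. We may suppose that $s_j\to0$, since otherwise the limit in (b) is zero.

Fix concentric discs $D\Subset D'\Subset D''\Subset\HH$. For large $j$, Lemma \ref{l:clusters} splits the support over $D''$ into $k$ pieces; if $k=1$ we take a single piece. By Remark \ref{r:pieces}, the pieces have degrees $Q_a\ge1$ with sum $Q$. Each piece converges to a multiple of a single page, because its fibers have vanishing diameter.

Make this page horizontal and rescale $D$ to the unit disc. Over $D'$ the piece then satisfies Assumption \ref{a:cylinder} with $\eps\to0$. The mass bound comes from the monotonicity formula, and the bound on $\Pi$ from Lemma \ref{l:fibration}. We apply Theorem \ref{t:approx} with $s=Cs_j$, and then Corollary \ref{c:compact}(ii). We obtain average-free $Q_a$-valued local minimizers $N^a$ on $D$. After division by $s_j$, the $a$-th cluster over $z$ is asymptotically isometric to the set of values of $N^a(z)$, locally uniformly in $z$.

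For $l\ge k$, no set of an optimal covering by $l$ sets meets two clusters. So $\sigma_l^j(z)/s_j$ tends to the least $s$ such that the value sets of the $N^a(z)$ can be covered separately, with $l$ sets of diameter at most $s$ in all. For $l=k$ this number is $\max_a\diam N^a(z)$. Now let $D$ exhaust $\HH$. The maps $N^a$ are locally bounded uniformly in $D$, so by compactness we may take them to be defined on $\HH$. This proves (b).

If the sequence is $k$-linear, take $s_j=\sigma_k^j(\ii)$. Then $|N^a|\le Cy$, so each $N^a$ is linear by Theorem \ref{t:Liouville}(a). The limits of $\sigma_l^j/s_j$ are then multiples of $y$. The limit for $l=Q$ vanishes because $\sum Q_a=Q$. This is (a) for $k+1$.
\end{proof}

\begin{lemma}\label{l:growth}
Suppose that all zooms of a flattening sequence are $(k-1)$-linear. Suppose that $\limsup_j\sup_{B_r^+}\sigma_k^j/s_j\le Cr^K$ for all $r\ge1$. Then a subsequence of $\sigma_k^j/s_j$ converges to a multiple of $y$, uniformly on bounded subsets of $\HH$.
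\end{lemma}

\begin{proof}
Fix $r\ge1$ and consider the function
\[
\frac{\sigma_k^j(z)}{s_j}\Big(\frac{r-|z|}y\Big)^{1/2}\qquad\text{on }B_r^+ .
\]
Its supremum is finite by \eqref{e:rho}. We claim that the suprema are bounded in $j$. If not, choose points $z_j$ at which the function exceeds half its supremum. Along a subsequence, $(r-|z_j|)/y_j\to\infty$. In the zoom at $z_j$ we then have $\sigma_k^j/\sigma_k^j(\ii)\le(2+o(1))\sqrt y$ on compact sets. Lemma \ref{l:limits}(b) gives $\sigma\in\mathscr L$ with $\sigma(\ii)=1$ and $\sigma\le2\sqrt y$. This contradicts Theorem \ref{t:Liouville}(a).

Hence $\sigma_k^j/s_j\le C_r\sqrt y$ on $B_{r/2}^+$. So the convergence in Lemma \ref{l:limits}(b) is uniform on bounded sets, and Theorem \ref{t:Liouville}(a) applies to the limit.
\end{proof}

\begin{proposition}[Persistence]\label{p:persistence}
Every zoom of a $k$-linear flattening sequence is $k$-linear.
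\end{proposition}

\begin{proof}
By induction we may assume that all zooms are $(k-1)$-linear. Consider the zoom at $t_j+\ii y_j$, and let $S_j(r)=\sup_{B_r^+(t_j)}\sigma_k^j$. We claim that, for each fixed $R$ and all large $j$,
\begin{equation}\label{e:doubling}
S_j(2r)\le3S_j(r)\qquad\text{for all }r\le R .
\end{equation}
By $k$-linearity, the radii which violate \eqref{e:doubling} tend to $0$. If there are any, choose one, $r_j$, which is larger than half their supremum. Lemma \ref{l:growth} applies to the zoom at $t_j+\ii r_j$, with $\sigma_k^j$ divided by $S_j(2r_j)$. The limit is a nonzero multiple of $y$. So $S_j(2r_j)/S_j(r_j)\to2$, a contradiction.

By \eqref{e:doubling}, $S_j(y_j)$ is positive, and Lemma \ref{l:growth} applies to the given zoom with $\sigma_k^j$ divided by $S_j(y_j)$. Every subsequential limit equals $y$.
\end{proof}

\subsection{Proof of Theorem \ref{t:decomposition}}
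For a dyadic subinterval $I$ of $[-1,1]$, let $W_I=I\times[|I|,2|I|]$ and let $z_I$ be the center of this square. For each $j$ we define levels $k(I)$, starting from the largest interval. The level $k(I)$ is the least $k\le Q-1$ such that
\begin{equation}\label{e:gap}
\sigma_{k+1}(z_I)\le\tfrac1{100}\,\sigma_k(z_I)
\end{equation}
and such that $k$ is at least the level of the parent of $I$. For $I=[-1,1]$ we require $k\ge1$ instead. If there is no such $k$, we set $k(I)=Q$.

We claim that if $k(I_j)\ge k$ for all $j$, then the zoom at $z_{I_j}$ is $k$-linear. For $k=1$ this is Proposition \ref{p:persistence}. For $k\ge2$, let $J_j\supset I_j$ be the largest interval of level at least $k$. By induction the zoom at $z_{J_j}$ is $(k-1)$-linear. By construction, $\sigma_k(z_{J_j})>\frac1{100}\sigma_{k-1}(z_{J_j})$. So $c_k>0$ in Lemma \ref{l:limits}(a). Since $\sigma_k\le\sigma_{k-1}$, the convergence there is uniform on bounded sets, and this zoom is $k$-linear. Proposition \ref{p:persistence} gives the claim.

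Since $c_Q=0$, the same argument shows that for large $j$ all levels are at most $Q-1$. The claim, Lemma \ref{l:limits}(a) and \eqref{e:gap} also show that, for large $j$ and every $I$,
\[
\inf_{W_I}\sigma_{k(I)}>0\qquad\text{and}\qquad\sup_{W_I}\sigma_{k(I)+1}\le\tfrac1{10}\inf_{W_I}\sigma_{k(I)} .
\]
Indeed, otherwise we could zoom at a sequence of exceptional intervals. Fix such a $j$. By Lemma \ref{l:clusters}, the support over each $W_I$ consists of $k(I)+1$ pieces. If two squares share a segment, then over that segment each piece of the square with the higher level lies in one piece of the other square.

Color one piece over the top square red and the other pieces blue. Color each piece over a child like the piece over the parent which contains it along their common segment. This is well defined because levels do not decrease from parent to child.

Two adjacent squares of the same size receive the same coloring over the top endpoint of their common side, by induction on the generation. So they receive the same coloring over the whole side. The coloring is thus well defined over $[-1,1]\times(0,4]$. The red set and the blue set are locally finite unions of compact sets, and each of them meets every fiber.\qed

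\section{Finite order of contact}\label{s:order}

\begin{proposition}\label{p:order}
Under the assumptions of Theorem \ref{t:order} there is $K$ such that, for all large $j$, the function $|z|^{-K}\sigma_1^j(z)$ is unbounded near $0$.
\end{proposition}

Theorem \ref{t:order} follows at once. Let $S_j(r)=\sup_{B_r^+}\sigma_1^j$. By the proposition we can choose $r_j\to0$ such that $r^{-K}S_j(r)\le2r_j^{-K}S_j(r_j)$ for all $r\in[r_j,1]$. By Lemma \ref{l:growth}, the zoom at $\ii r_j$ is $1$-linear.

To prove the proposition, suppose that along a subsequence $\sigma_1^j\le|z|^{K_j}$ near $0$, with $K_j\to\infty$. We drop the index $j$ and write $\sigma=\sigma_1$. Limits are taken as $j\to\infty$, and constants do not depend on $j$ unless we say so. For the facts on quasiconformal maps used below, see \cite{AIM}.

\subsection{A conformal parameter}
The current has positive degree over $B_1^+$. So for almost every $z\in B_1^+$ there is a point of $F(z)$ at which $T$ has an approximate tangent plane, and at which $d\Pi$ maps this plane isomorphically onto $\R^2$, preserving orientation. Choose such a point measurably, and transport the metric of the tangent plane by $d\Pi$. This defines a Beltrami coefficient on $B_1^+$. We set it equal to $0$ where its modulus exceeds $\frac1{100}$, and also outside $B_1^+$. Then we extend it to the plane by reflection.

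Let $\zeta$ be the quasiconformal map with this coefficient which fixes $0$, $1$ and $\infty$. It preserves $\HH$. Both $\zeta$ and its inverse are H\"older continuous with exponent $\frac{99}{101}$, uniformly on bounded sets. By \eqref{e:rho},
\begin{equation}\label{e:rhozeta}
C^{-1}(\im\zeta)^2\le\rho\le C(\im\zeta)^{2/3}\qquad\text{in }B_1^+ .
\end{equation}

Given a sequence of points $z_0\to0$, with images $\zeta_0=\zeta(z_0)$, set
\[
\hat\zeta(z)=\frac{\zeta(t_0+y_0z)-\re\zeta_0}{\im\zeta_0}.
\]
These maps are quasiconformal and fix $\pm\ii$ and $\infty$, so they obey uniform H\"older bounds of the same kind. In the zoom at $z_0$ the tangent planes converge in measure to the pages. Hence the Beltrami coefficients of $\hat\zeta$ tend to $0$ in measure, and
\begin{equation}\label{e:zetahat}
\hat\zeta(z)\to z\qquad\text{locally uniformly.}
\end{equation}

From now on we regard $\sigma$ also as a function of $\zeta=e^{-a+\ii\vartheta}$. Near $0$ we have $\sigma\le|\zeta|^{K/2}$.

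\subsection{The weight}
The function $L(a)=-\log\sup\{\sigma(\zeta):|\zeta|\le e^{-a}\}$ is finite and nondecreasing, and it tends to $\infty$ with $a$. We choose a scale as in Borel's growth lemma. For large $b$, define $h>0$ by
\[
b-h=\inf\big\{a\in[b-2,b):L(a)<(b-a)^{-16}\big\}.
\]
Then $h\to0$ as $b\to\infty$, and
\begin{equation}\label{e:Borel}
L(b-h)\le h^{-16},\qquad L(a)\ge(b-a)^{-16}\quad\text{for }b-2\le a<b-h .
\end{equation}
For each $j$ we take $b\ge j$ so large that $h^{-18}\ge K$ and that $\sigma\le|\zeta|^{K/2}$ for $a\ge b-2$.

Choose a smooth nonincreasing function $\tau(a)$ which equals $h^{-18}$ for $a\le b+1$, equals $K/10$ for large $a$, and satisfies $|(\sqrt\tau)'|+|(\sqrt\tau)''|\le\frac1{100}$. Define
\[
\eta=\tau(a)\sin\vartheta,\qquad\varphi=\int_b^a\tau-\frac12\log\im\zeta-\sqrt\eta .
\]
The logarithmic term is subharmonic, and $-(\sqrt{\sin\vartheta})''\ge\frac14(\sin\vartheta)^{-3/2}$. Therefore
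\begin{equation}\label{e:subharmonic}
\Delta_\zeta\varphi\ge\frac1{|\zeta|^2}\Big(\tau'-|(\sqrt\tau)''|+\frac{\sqrt\tau}{4(\sin\vartheta)^{3/2}}\Big)\ge\frac{\sqrt\eta}{5(\im\zeta)^2}.
\end{equation}

By \eqref{e:rhozeta} and $\sigma\le2\rho$, we have $\sigma(\im\zeta)^{-1/2}\le C\sigma^{1/4}\le C|\zeta|^{K/8}$. So for each $j$ the function $e^\varphi\sigma$ is bounded on $\{a\ge b-2h\}$. Choose a point $\zeta_0=\zeta(z_0)$ in this region such that, throughout the region,
\begin{equation}\label{e:nearmax}
e^\varphi\sigma\le2e^{\varphi(\zeta_0)}\sigma(\zeta_0).
\end{equation}
A subscript $0$ will denote evaluation at $\zeta_0$.

For $b-2h\le a\le b-\frac32h$ we have $e^\varphi\sigma\le C\exp(-\frac32h^{-17})$. By \eqref{e:Borel}, there is a point with $a\ge b-h$ at which $e^\varphi\sigma\ge\frac12\exp(-h^{-17}-h^{-16}-h^{-9})$. Hence $a_0>b-\frac32h$. Moreover $\tau_0\to\infty$, and either $a_0>b+1$ or $\tau_0^{-1/8}=h^{9/4}$. It follows that for any fixed $C$ and large $j$,
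\begin{equation}\label{e:range}
\text{\eqref{e:nearmax} holds whenever }|\zeta-\zeta_0|\le C\tau_0^{-1/8}|\zeta_0| .
\end{equation}
After passing to a subsequence, either $\eta_0$ converges or $\eta_0\to\infty$.

\subsection{The case $\eta_0\to\bar\eta<\infty$}
Here $\im\zeta_0/|\zeta_0|=\eta_0/\tau_0\to0$. Along a subsequence we have, locally uniformly for $z\in\HH$,
\[
\varphi(\re\zeta_0+z\im\zeta_0)-\varphi(\zeta_0)\to\mp\bar\eta t-\tfrac12\log y-\sqrt{\bar\eta}\,(\sqrt y-1).
\]
We zoom at $z_0$ and use \eqref{e:zetahat}, \eqref{e:range} and Lemma \ref{l:limits}(b). We obtain $\sigma_\infty\in\mathscr L$ with
\[
\sigma_\infty(\ii)=1,\qquad\sigma_\infty\le2\sqrt y\,\exp\big(\pm\bar\eta t+\sqrt{\bar\eta}\,(\sqrt y-1)\big).
\]
This contradicts Theorem \ref{t:Liouville}: part (a) if $\bar\eta=0$, and part (b) if $\bar\eta>0$.

\subsection{The case $\eta_0\to\infty$}
Set
\[
\lambda=\eta_0^{7/8},\qquad d=\eta_0^{-1/8}\im\zeta_0=\frac{\lambda|\zeta_0|}{\tau_0}.
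\]
Then $\lambda\le h^{-63/4}$ and $h^{18}|\zeta_0|\le d\le\tau_0^{-1/8}|\zeta_0|$. On any disc $B_{Cd}(\zeta_0)$ with $C$ fixed, \eqref{e:nearmax} holds by \eqref{e:range}. Direct differentiation and \eqref{e:subharmonic} give, on the same disc,
\begin{equation}\label{e:phi}
d\,|\nabla\varphi|=(1+o(1))\lambda,\qquad d^2|\nabla^2\varphi|\le\lambda,\qquad d^2\Delta\varphi\ge\tfrac16\lambda^{2/7}.
\end{equation}
We will contradict Proposition \ref{p:Carleman} on the part of the current which lies over such a disc.

\step{Step 1. Flatness at the scale $d$.}
Let $d\le r\le|\zeta_0|/2$ and $|\zeta-\zeta_0|\le r$. By \eqref{e:Borel}, and since $h\le(r/|\zeta_0|)^{1/18}$,
\[
\sigma(\zeta)\le\exp\big(-(2h+2r/|\zeta_0|)^{-16}\big)\le C(r/|\zeta_0|)^8 .
\]
Taking the geometric mean with $\sigma\le|\zeta|^{10}$ gives $\sigma(\zeta)\le C|\zeta_0|r^4$.

Now zoom at $z_0$, and choose $r_*>0$ with $|\hat\zeta(\ii+r_*)-\ii|=\eta_0^{-1/8}$. The H\"older bounds give $r_*\to0$ and $r_*\ge c\eta_0^{-1/4}$. Together with \eqref{e:rhozeta}, they show that in the zoom
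\[
\sigma(z)\le C|\zeta_0|\max\{|z-\ii|,r_*\}^2\qquad\text{for }|z-\ii|\le\tfrac13 .
\]
Since $\zeta_0\to0$, the limiting book has one page. We make this page horizontal, and we move a point of $F(\ii)$ to the origin. By Corollary \ref{c:smallscale}, the dilation $S$ of the current by $1/r_*$ satisfies Assumption \ref{a:cylinder} with $R=4$ and $\eps\to0$. We rescale $\Pi$ accordingly.

The fiber of $S$ through the origin has diameter $m=\sigma(\zeta_0)/(\rho(z_0)r_*)>0$. By quasiconformality, $\spt S\cap\bC_4$ lies over a disc $B_{Cd}(\zeta_0)$. So by \eqref{e:nearmax} and \eqref{e:phi} all its fibers have diameter at most $s:=e^{C\lambda}m$. Next, $\sigma(\zeta_0)\le|\zeta_0|^5\exp(-\frac12(2h)^{-16})$ and $\rho(z_0)r_*\ge c|\zeta_0|^2\tau_0^{-3}$. Thus
\[
m\le Ch^{-54}\exp\big(-\tfrac12(2h)^{-16}\big).
\]
Since $\lambda\le h^{-63/4}$, we conclude that $\lambda=o(|\log s|)$. Theorem \ref{t:approx}, rescaled, now gives $u$, $f$, $N$ and $M$ over $B_2$.

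\step{Step 2. The parameter $\zeta$ is almost holomorphic on $M$.}
Let $Z(x)$ be the value of $(\zeta-\zeta_0)/d$ on the sphere through $(x,u(x))$. The maps $x\mapsto\Pi(x,u(x))$ tend to the identity in $C^1$. So the Beltrami coefficient of $Z$ with respect to $M$ is at most $\frac1{50}$ in modulus. By the choice of $r_*$, a subsequence of the maps $Z$ converges uniformly to an injective map.

By Theorem \ref{t:approx}(a), for parameters outside a set of measure $Cs^{2+\beta}$, the tangent plane used to define $\zeta$ is a tangent plane to the graph of $u+f$. It is then within $Cs^\beta$ of the tangent plane to $M$ on the same sphere, and the truncation at $\frac1{100}$ is inactive. So the Beltrami coefficient of $Z$ is at most $Cs^\beta$ outside a set of measure $Cs^{2+\beta}$.

The maps $Z$ are bounded in $W^{1,4}(B_{3/2})$, because their dilatation is small. H\"older's inequality gives $\|\bar\partial_MZ\|_{L^3(B_{3/2})}\le Cs^\beta$. Subtracting a Cauchy transform in isothermal coordinates, we find a function $Z^*$ on $B_{3/2}$ which is holomorphic on $M$ and satisfies $|Z-Z^*|\le Cs^\beta$. Since $|u(0)|\le Cs$, we may also arrange that $Z^*(0)=0$. The functions $Z^*$ converge to an injective holomorphic function. Hence $C^{-1}\le|\nabla Z^*|\le C$ and $|\nabla^2Z^*|\le C$ on $B_1$.

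\step{Step 3. Conclusion.}
By \eqref{e:phi}, the function $\varphi^*=\varphi(\zeta_0+dZ^*)-\varphi(\zeta_0)$ satisfies \eqref{e:weight} on $B_1$. A point $X=(x,w)\in\spt S\cap\bC_1$ is within $Cs$ of $(x,u(x))$. So the value of $\varphi-\varphi(\zeta_0)$ on the sphere through $X$ is $\varphi^*(x)+O(\lambda s^\beta)$. By Theorem \ref{t:approx}(b),
\[
\diam N(x)=(1+o(1))\diam F(X)+O(s^{1+\beta}),
\]
and $s^{1+\beta}=o(e^{-C\lambda}m)$ for every fixed $C$. Since $\bar N=0$, the quantities $|N|$ and $\diam N$ are comparable. Thus \eqref{e:nearmax} implies \eqref{e:max} for $\varphi^*$. This contradicts Proposition \ref{p:Carleman}.

The proofs of Proposition \ref{p:order}, Theorem \ref{t:order} and Theorem \ref{t:main} are complete.\qed

\section{Dini arcs: proof of Theorem \ref{t:Dini}}\label{s:Dini}

Let $q=0$, parametrize $\Gamma$ by arclength, and assume that the modulus $\omega$ is nondecreasing with $\omega(r)\ge r$. Theorem \ref{t:main} gives the sheets $\Lambda_i$. By Section \ref{s:reduction}, each sheet meets each fiber once.

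Proposition \ref{p:flattening}, applied to the constant sequence $T$, gives a flattening sequence of blow-ups at $0$. Any sequence of normalizations at points $z_j\to0$ has a subsequence which is a zoom of it. By Remark \ref{r:pieces}, the same holds for each $\cur{\Lambda_i}$ and for sums of two of them. By Theorem \ref{t:approx} with $s=0$, a single sheet subconverges smoothly off the axis to a half-plane in every such sequence.

\subsection{Each sheet is $C^1$}
Fix a sheet $\Lambda$. For $p\in\Gamma$, let $r\,\bh(p,r)$ be the least value of $\sup_{\Lambda\cap\bB_r(p)}\dist(\cdot,p+P)$ among the planes $P\supset T_p\Gamma$. We claim that there are $\theta\in(0,1)$ and $C$ such that, for small $|p|$ and $r$,
\begin{equation}\label{e:decay}
\bh(p,\theta r)\le\tfrac12\bh(p,r)+C\omega(r).
\end{equation}

Fix a small dimensional constant $\theta$. If the claim fails, there are $p_j\to0$ and $r_j\to0$ which violate \eqref{e:decay} with $C=j$. Then $\bh_j=\bh(p_j,r_j)\to0$ and $\omega(r_j)=o(\bh_j)$. Rescale $\bB_{r_j}(p_j)$ to the unit ball, and let $w_j$ be the coordinate normal to the optimal plane, divided by $\bh_j$. On the rescaled sheet we have $|w_j|\le1$ and $\Delta w_j=o(1)$, and on its boundary arc $w_j=o(1)$.

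Let $y=\im\Pi$. Smooth convergence in all zooms gives $\Delta\sqrt y\le-\frac15y^{-3/2}$ for large $j$. For a boundary point $p'\in\bB_{3/4}$, the maximum principle in $\bB_{1/4}(p')$ yields
\[
|w_j|\le o(1)+C|X-p'|^2+C\sqrt y .
\]
So $w_j$ subconverges uniformly in $\bB_{1/2}$ to a harmonic function $w$ on a half-disc, which vanishes on the diameter. By reflection, $|w-ax_2|\le C_0|x|^2$ for some vector $a$ and a dimensional constant $C_0$. Hence $\bh(p_j,\theta r_j)\le(C_0\theta+o(1))\bh_j$, a contradiction.

Let $\theta^\alpha=\frac12$. Iterating \eqref{e:decay} gives
\[
\bh(p,r)\le\tilde\omega(r):=Cr^\alpha+C\int_1^\infty\omega(\min\{rt,1\})\,t^{-1-\alpha}\,dt .
\]
The function $\tilde\omega$ is nondecreasing, doubling and Dini. So the optimal planes converge as $r\downarrow0$, uniformly in $p$. Consider a point of $\Lambda$ at distance $d$ from $\Gamma$. By interior estimates, the second fundamental form there is at most $C\tilde\omega(d)/d$, and the tangent plane is within $C\tilde\omega(d)$ of a nearby optimal plane at scale $4d$. Therefore the tangent planes extend continuously to $\Gamma$.

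Let $\bp$ be the projection on the tangent plane at $0$. In suitable coordinates, the differential of $\bp\circ(\Pi|_\Lambda)^{-1}$ tends to the identity at $0$. So this map is bi-Lipschitz on a small half-disc. Thus $\Lambda$ is a $C^1$ graph, up to the boundary, over one side of $\bp(\Gamma)$.

\subsection{Transversality}
By continuity it suffices to show that the tangent half-planes at $0$ are distinct. Suppose that two sheets have the same one. They are then graphs of functions $u_1,u_2$ over a common domain $D=\{x_2>\psi(x_1)\}$, with $Du_1(0)=Du_2(0)=0$. Let $v=u_1-u_2$.

We use the regularized distance $d$ defined by $x_2=\psi_d(x_1)+d$, where $\psi_d$ is the mollification of $\psi$ at scale $d$. It satisfies $Dd\to e_2$ at $0$ and $|D^2d|\le C\tilde\omega(d)/d$. Subtracting the two minimal surface systems gives
\[
|Lv|\le C\frac{\tilde\omega(d)}d\big(|Dv|+|v|\big),\qquad v=0\ \text{on }\partial D .
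\]
Here $L=a^{ik}\partial_{ik}$ is a scalar operator with continuous coefficients, and $a^{ik}(0)=\delta^{ik}$.

Apply Theorem \ref{t:order} and Proposition \ref{p:persistence} to the sum of the two sheets. They show that $\sigma_1(rz)/\sigma_1(\ii r)\to y$ as $r\downarrow0$, uniformly on bounded sets. Near $0$, the chord which joins the two points of a fiber is almost vertical. So $|v(x)|=(1+o(1))\,\sigma_1(\Pi(x,u_1(x)))$, and
\begin{equation}\label{e:vlinear}
\frac{|v(rx)|}{\sigma_1(\ii r)}\to x_2\qquad\text{uniformly on bounded sets.}
\end{equation}
In particular $\sup_{B_r}|v|\ge r^{3/2}$ for small $r$. So $\mathsf M(r)=\sup_{B_r}|Dv|$ is at least $c\sqrt r$, and there are $r_j\to0$ with $\mathsf M(2r_j)\le2\mathsf M(r_j)$.

Let $v_j=v(r_j\,\cdot)/(r_j\mathsf M(r_j))$, and rescale $D$, $d$ and $L$ accordingly. In $B_2$ we have $|Dv_j|\le2$ and
\[
|Lv_j|+|Ld|\le\frac{\omega_j(d)}d,\qquad\text{where }\omega_j=C\tilde\omega(r_j\,\cdot)\ \text{ and }\int_0^3\omega_j(t)\,\frac{dt}t\to0 .
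\]
A subsequence of $v_j$ converges uniformly to a harmonic function $v_\infty$. By \eqref{e:vlinear}, $|v_\infty|$ is a multiple of $x_2$. Since $|v_\infty|$ is harmonic as well, $v_\infty$ has constant direction. So $v_\infty=ax_2$ for a vector $a$, and $e_j:=\sup_{D\cap B_2}|v_j-ad|\to0$.

Let $b_j(d)=\int_0^d\int_t^3\omega_j(s)\,\frac{ds}s\,dt$. Then $0\le b_j\le o(1)\,d$ and $Lb_j\le-\omega_j(d)/(2d)$. For $x_0\in\partial D\cap B_{3/2}$, compare the components of $v_j-ad$ in $D\cap B_{1/4}(x_0)$ with
\[
\pm\big(Cb_j(d)+16e_j(|x-x_0|^2+4d-4d^2)\big).
\]
This gives $|v_j-ad|\le o(1)\,d$ in $D\cap B_{5/4}$. Interior $W^{2,p}$ estimates, on discs of radius comparable to $d$, then show that $Dv_j\to a\otimes e_2$ uniformly in $D\cap B_1$. But $Dv_j(0)=0$ and $\sup_{B_1}|Dv_j|=1$. This contradiction completes the proof.\qed

\section{Optimality: proof of Theorem \ref{t:sharp}}\label{s:sharp}

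The example rests on the failure of Hopf's lemma in convex domains which are not Dini. We use the following theorem of Apushkinskaya and Nazarov \cite{AN}. Let $\psi\ge0$ be convex, with $\psi(0)=0$, and suppose that $\max_{|t|\le r}\psi(t)/|t|$ violates the Dini condition. Let $u$ be a positive solution of a uniformly elliptic equation $a^{ik}\partial_{ik}u=0$ in $\{x_2>\psi(x_1)\}$ near $0$, which vanishes continuously on the boundary. Then $u(0,x_2)=o(x_2)$.

Take $\psi(t)=\frac12\int_0^{|t|}\omega$. Its graph $\Gamma\subset\R^2\times\{0\}$ has a unit tangent with modulus $\omega$. By concavity, $\psi(r)/r\ge\omega(r)/4$. Let $D=\{x\in B_1:x_2>\psi(x_1)\}$, which is convex. Let $u$ solve the minimal surface equation in $D$ with boundary values $x_2-\psi(x_1)$. Comparison with affine functions gives $0<u\le x_2-\psi(x_1)$ in $D$.

By the interior gradient estimate, $Du$ is bounded near $0$. So the equation is uniformly elliptic there, and $u(0,x_2)=o(x_2)$. Every blow-up of $u$ at $0$ is then a nonnegative solution in the half-plane which vanishes on a ray. By the strong maximum principle it vanishes identically.

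Let $T=\bG_0+\bG_u$, where both graphs are taken over $D$. Near $0$ we have $\partial T=2\cur\Gamma$. The tangent cone at $0$ is a half-plane with multiplicity $2$, so the density is $1$. The two sheets are distinct and tangent at $0$, so $0$ is not regular.

It remains to check that $T$ is area-minimizing. Each of the two graphs is area-minimizing, because $D$ is convex. After projecting on $\overline D\times\R$, a competitor for $T$ has the form $T+\partial(h\cur{\R^3})$. Here $h$ is an integer-valued $BV$ function with compact support in $\overline D\times\R$. In $D\times\R$ set
\[
f=\mathbf 1_{\{x_3<0\}}+\mathbf 1_{\{x_3<u\}}+h,\qquad h_0=\mathbf 1_{\{f\ge2\}}-\mathbf 1_{\{x_3<0\}},\qquad h_1=\mathbf 1_{\{f\ge1\}}-\mathbf 1_{\{x_3<u\}} .
\]
The mass of the competitor is $|Df|(D\times\R)+\int_{\partial D\times\R}|h|$. Since $u\ge0$, we have $|h|\ge|h_0|+|h_1|$. By the coarea formula, this mass is at least
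\[
\mathbf M\big(\bG_0+\partial(h_0\cur{\R^3})\big)+\mathbf M\big(\bG_u+\partial(h_1\cur{\R^3})\big)\ge\mathbf M(T).\qed
\]

\end{document}
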